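\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\X}{\mathcal X}
\newcommand{\A}{\mathcal A}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\Srand}{S_{\mathrm{rand}}}
\newcommand{\Sdet}{S_{\mathrm{det}}}

\title{Analysis of linearly perturbed Markov chains and the\\ memory complexity of uniformity testing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Uniformity testing is the task of deciding whether independent samples on $n$ symbols are uniform or come from a law at total variation distance at least $\eps$ from uniform. Berg, Ordentlich and Shayevitz asked how many states a time-invariant machine needs for this task when samples are unlimited, and they proved the bounds $\Omega(n+1/\eps)$ and $O(n\log n/\eps)$. We show that neither bound is tight. The answer is $\Theta(n+\sqrt n/\eps)$, for deterministic and randomized machines alike. For randomized machines we also determine the dependence on the error probability. The lower bound comes from viewing a machine as a linearly perturbed Markov chain and eliminating all states outside a randomly chosen set. This gives a general estimate for the second order term of a stationary distribution. The upper bound comes from chains in which two absorbing states compete through rare transitions. We further show that closeness testing has the same complexity, and that estimating entropy to a fixed accuracy takes $\Theta(n)$ states.
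\end{abstract}

\section{Introduction}

\subsection{Background}

The number of internal states needed to solve a statistical problem from an unending stream of data is a basic measure of its difficulty. Hellman and Cover \cite{HC} introduced this measure for tests between two simple hypotheses and found the optimal error for each number of states. Much less is known for composite hypotheses on large alphabets.

The central example is uniformity testing. For a fixed error probability, Berg, Ordentlich and Shayevitz \cite{BOSunif} proved that the least number of states is
\begin{equation}\label{eq:known}
\Omega(n+1/\eps)\qquad\text{and}\qquad O(n\log n/\eps).
\end{equation}
They left the gap open; see also their survey \cite{BOSsurvey}. To our knowledge, \eqref{eq:known} has not been improved since. For $\eps=1/n$ the two bounds differ by a factor of $n\log n$.

\subsection{Focus of our work}

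We close this gap. Write $L=\ln(1/\delta)$, where $\delta$ is the error probability. We prove that the least number of states of a randomized tester is
\begin{equation}\label{eq:answer}
\Theta\Big(n+\frac{\sqrt{nL}+L}{\eps}\Big),
\end{equation}
with absolute constants (Theorem \ref{thm:main}). Deterministic testers attain the same order when $L\le n/\ln^2 n$, and also for every fixed $\delta$. The optimal number of \emph{samples} is $\Theta((\sqrt{nL}+L)/\eps^2)$ \cite{Paninski,DGPP}. Thus the memory complexity is of the order of $n$ plus $\eps$ times the sample complexity.

Our starting point is the analysis of singularly perturbed Markov chains by Bruno, Campos, Fu, Del Vecchio and Williams \cite{Bruno}, which was motivated by epigenetic cell memory. They retain a small set of states and eliminate the others by inverting the generator on the complement. The terms in the expansion of the stationary distribution then follow one after another from the same linear system. In their setting, the retained states are the absorbing states of the unperturbed chain.

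An arbitrary tester has no such distinguished states, and our new step is to retain a \emph{random} set of $k$ of its $S$ states. On average, the chain meets this set after seeing about $S/k$ distinct states. If a perturbation has no first order effect on the retained states, its first order effect elsewhere is therefore of size $S/k$ on average. Its second order effect is then at most of size $S^2/k$. Taking $k$ proportional to $n$ yields the term $\sqrt{nL}/\eps$ in \eqref{eq:answer}.

\subsection{Related work}

The closest work is \cite{BOSunif}. The lower bound $\Omega(n)$ is due to its authors, and the term $L/\eps$ follows from \cite{HC}. We include short proofs of both. The term $\sqrt{nL}/\eps$ and the matching testers are new. Leighton and Rivest \cite{LR} studied the estimation of a coin's bias with finite memory, and Berg et al.\ \cite{BOSbias} solved that problem with deterministic machines assembled from small testing chains. Our testers are also assembled from small chains, and they use von Neumann's device of comparing two tosses \cite{vN}. Trade-offs between samples and bits of memory are studied in \cite{DGKR,CY}. Those results concern a different regime and do not determine the least number of states.

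Eliminating states of a Markov chain is a classical technique \cite{Meyer}. So is the fact that relative changes of size $\theta$ in the rates change the stationary probabilities by a relative amount $O(S\theta)$ \cite{HC,OC}. This first order estimate gives only the bound $L/\eps$. The idea of imposing one equation for each of a few selected states also appears in Kumar's lower bound for algebraic branching programs \cite{Kumar}. To pass from a local estimate to a distant distribution, we adapt the method of freezing coordinates from discrepancy theory \cite{BF,LM}.

For identity testing, our upper bound involves the $2/3$-quasinorm that Valiant and Valiant \cite{VV} found in the sample complexity. For closeness testing, we use the $\ell_1$ embeddings of Berinde et al.\ \cite{BGIKS}. For entropy estimation to a fixed accuracy, the bounds in \cite{BOSent} are $\Omega(n)$ and $O(n\log^4 n)$.

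\subsection{Outline of the paper}

Section \ref{sec:example} describes two simple machines that suggest \eqref{eq:answer}. Section \ref{sec:setup} contains the definitions, and Section \ref{sec:main} the main results. Closeness testing and entropy estimation are treated in Section \ref{sec:further}, and Section \ref{sec:conclusion} lists what remains open. The longer proofs are in the Supplementary Information (SI), which follows the references.

\subsection{Preliminaries and notation}

Let $[n]=\{1,\dots,n\}$, let $u$ be the uniform law on $[n]$, and let $\TV(p,q)=\frac12\|p-q\|_1$. For a nonnegative vector $w$, put $\|w\|_{2/3}=(\sum_i w_i^{2/3})^{3/2}$. Measures are row vectors, and $\one$ is the column vector of ones. For a measure $\pi$ and a function $f$, we write $\pi f$ for the measure with entries $\pi_sf(s)$. A $Q$-matrix has nonnegative off-diagonal entries and zero row sums. Throughout, $0<\delta\le1/3$ and $L=\ln(1/\delta)>1$. Constants in $O$, $\Omega$ and $\Theta$ are absolute unless a parameter is said to be fixed.

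\section{Motivating Example: Testers with Two Absorbing States}\label{sec:example}

\subsection{Pattern machine}

Consider a machine with states $1,\dots,n$ and two absorbing states, \emph{accept} and \emph{reject}. It starts in state $1$. In state $x$, it advances if the next sample equals $x$, and advancing from $n$ leads to accept. On any other sample it moves to reject with probability $\eta=\delta n^{-n}$, and otherwise returns to state $1$.

If the samples have law $p$, one attempt succeeds with probability $\alpha=\prod_xp_x$. The machine therefore accepts with probability
\[
\frac{\alpha}{\alpha+(1-\alpha)\eta}.
\]
For $p=u$ this is at least $1-\delta$. If $\TV(p,u)\ge\eps$, Pinsker's inequality gives $\alpha\le n^{-n}e^{-2n\eps^2}$, so the acceptance probability is at most $2e^{-2n\eps^2}/\delta$. Hence $n+2$ states suffice whenever $n\eps^2\ge2L$. As in the reduced chains of \cite{Bruno}, the outcome is decided by the ratio of two very small transition probabilities.

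\subsection{Walk machine}

For smaller $\eps$, each discrepancy must be amplified. Take a coin whose two sides have probabilities $(1\pm\beta)/2$, and use it to run a walk from $0$ until it reaches $k$ or $-k$. The odds of the two endpoints are $(1+\beta)^k:(1-\beta)^k$. Two independent walks thus end on opposite sides with probability
\begin{equation}\label{eq:walk}
\frac{1}{2\cosh^2(k\operatorname{artanh}\beta)}\le\frac1{2\cosh^2(k\beta)},
\end{equation}
and this probability is $1/2$ when $\beta=0$. Running both walks, while remembering where the first ended, takes $3(2k-1)$ states.

Now take one coin for each symbol $x$, comparing $p_x$ with $1/n$, and ask for opposite endpoints for every coin in turn. If each bias is about $\eps\le1/k$, the chance of success drops by a factor $\exp(-\Theta(nk^2\eps^2))$. With $S\approx nk$ states, the exponent is of order $S^2\eps^2/n$. Section \ref{sec:upper} turns this observation into a tester, and Section \ref{sec:lower} shows that no machine has a larger exponent, up to a constant.

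\section{Basic Setup and Definitions}\label{sec:setup}

\subsection{Linearly perturbed Markov chains}\label{sec:chains}

Let $Q$ be an irreducible $Q$-matrix on a set $\X$ of $S$ states, with stationary distribution $\pi$. Let $X$ be the corresponding continuous time chain. For a nonempty set $E\subseteq\X$, let $\tau_E=\inf\{r\ge0:X(r)\in E\}$, and write $\tau_s$ for $\tau_{\{s\}}$.

Let $G_E(z,t)$ be the expected time spent at $t$ before $\tau_E$, starting from $z$. It vanishes if $z$ or $t$ lies in $E$. On $E^c$, it is the inverse of the restriction of $-Q$. We use two standard elimination formulas (compare \cite[Section 4.1 and Supplement]{Bruno}). For $t\notin E$ and $s\in E$,
\begin{equation}\label{eq:elim}
\pi_t=\sum_{y\in E}\sum_{z\notin E}\pi_yQ_{yz}G_E(z,t),
\qquad
\PP_t[X(\tau_E)=s]=\sum_{z\notin E}G_E(t,z)Q_{zs}.
\end{equation}
Hats refer to the time reversed chain, whose generator is $\hat Q_{zs}=\pi_sQ_{sz}/\pi_z$. Transposing the restricted generator gives
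\begin{equation}\label{eq:rev}
\pi_zG_E(z,t)=\pi_t\hat G_E(t,z).
\end{equation}

Let $\mathcal R(Q)$ be the vector space of matrices $R$ such that $R\one=0$ and, for some $b\ge0$, $|R_{sz}|\le bQ_{sz}$ for all $s\ne z$. The least such $b$ is denoted by $\|R\|_Q$. For small $|\theta|$, the matrix $Q+\theta R$ is an irreducible $Q$-matrix.

Fix a state $s_*$, and let $\nu(\theta)$ be the invariant measure of $Q+\theta R$ with $\nu_{s_*}(\theta)=\pi_{s_*}$. By the first formula in \eqref{eq:elim} with $E=\{s_*\}$, it is analytic near $\theta=0$. Write
\[
\nu(\theta)=\pi+\theta\,\pi f_1+\theta^2\,\pi f_2+O(\theta^3).
\]
Comparing powers of $\theta$ in $\nu(\theta)(Q+\theta R)=0$ gives
\begin{equation}\label{eq:recursion}
(\pi f_1)Q+\pi R=0,\qquad(\pi f_2)Q+(\pi f_1)R=0,\qquad f_1(s_*)=f_2(s_*)=0.
\end{equation}
These equations determine $f_1$ and $f_2$, and $f_1$ depends linearly on $R$.

\subsection{Finite memory testers}

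\begin{definition}
An \textbf{$S$-state machine} on a finite alphabet consists of a set $\X$ of $S$ states, an initial state $s_0$, a set $\A\subseteq\X$ of accepting states, and a stochastic matrix $P_x$ on $\X$ for each symbol $x$. On reading $x$, the machine moves according to $P_x$. It is \textbf{deterministic} if all entries of these matrices are $0$ or $1$.
\end{definition}

If the samples are independent with law $p$, the successive states $M_0,M_1,\dots$ form a Markov chain with transition matrix $P(p)=\sum_xp_xP_x$. The \textbf{acceptance frequency} is
\[
a(p)=\lim_{T\to\infty}\frac1T\sum_{j=1}^T\PP[M_j\in\A].
\]
Suppose a family of null laws and a family of alternative laws are given. The machine is a \textbf{tester with error $\delta$} if $a(p)\ge1-\delta$ for every null law and $a(p)\le\delta$ for every alternative.

In uniformity testing, the null law is $u$ and the alternatives are the laws with $\TV(p,u)\ge\eps$. Let $\Srand(n,\eps,\delta)$ be the least number of states of such a tester, and let $\Sdet(n,\eps,\delta)$ be the least number for a deterministic one. There is no restriction on the number of samples or on the class structure of the chain.

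\section{Main Results}\label{sec:main}

We first estimate the terms in \eqref{eq:recursion} for a general chain. We then derive lower bounds for testers, construct testers, and combine the two in Theorem \ref{thm:main}.

\subsection{Stationary distributions}

\subsubsection{The first order term}

The next lemma says that a response which vanishes on $F$ is controlled by the states that the reversed chain visits on its way to $F$.

\begin{lemma}\label{lem:local}
Let $b:\X\to[0,\infty)$, and let $R$ satisfy $R\one=0$ and $|R_{sz}|\le b(s)Q_{sz}$ for $s\ne z$. Suppose that $(\pi f)Q+\pi R=0$ and that $f$ vanishes on a nonempty set $F$. Then, for every $t\in\X$,
\[
|f(t)|\le2\sum_{s\in\X}b(s)\,\hat\PP_t[\tau_s\le\tau_F].
\]
\end{lemma}

The proof is in SI Section \ref{si:local}. A random choice of $F$ makes the right side small on average.

\begin{lemma}\label{lem:random}
For $1\le k\le S$, there is a set $F$ of $k$ states such that
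\[
\sum_{t\in\X}\sum_{s\in\X}\hat\PP_t[\tau_s\le\tau_F]\le\frac{S^2}{k}.
\]
\end{lemma}

\begin{proof}
Choose $F$ uniformly among the sets of size $k$, independently of the reversed chain. Almost surely the chain visits every state. List the states in the order of their first visits. The number of states $s$ with $\tau_s\le\tau_F$ is the position of the first member of $F$ in this list. Given the path, its mean is $(S+1)/(k+1)\le S/k$. Summing over the starting state $t$ shows that the bound holds on average over $F$.
\end{proof}

\subsubsection{The second order term}

\begin{theorem}\label{thm:curv}
Let $Q$ be an irreducible $Q$-matrix on $S$ states, and let $\A$ be a nonempty set of states. For $R\in\mathcal R(Q)$, let $\varphi_R(\theta)$ be the logarithm of the stationary probability of $\A$ under $Q+\theta R$.
\begin{enumerate}
\item[(i)] For every $R\in\mathcal R(Q)$, we have $|\varphi_R'(0)|\le4S\|R\|_Q$.
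\item[(ii)] For every integer $k\ge1$, there is a subspace of $\mathcal R(Q)$ of codimension at most $k$ on which
\[
\varphi_R''(0)\ge-\frac{16S^2}{k}\,\|R\|_Q^2.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
By scaling, we may assume $\|R\|_Q\le1$. Write $\langle f\rangle_E$ for the $\pi$-weighted average of $f$ over $E$. Since $\varphi_R=\ln\nu(\A)-\ln\nu(\X)$,
\begin{align}
\varphi_R'(0)&=\langle f_1\rangle_\A-\langle f_1\rangle_\X,\label{eq:d1}\\
\varphi_R''(0)&=2\langle f_2\rangle_\A-2\langle f_2\rangle_\X-\langle f_1\rangle_\A^2+\langle f_1\rangle_\X^2.\label{eq:d2}
\end{align}
Lemma \ref{lem:local} with $F=\{s_*\}$ and $b=1$ gives $|f_1|\le2S$. This proves (i).

For (ii), take $F$ from Lemma \ref{lem:random} if $k\le S$, and take $F=\X$ otherwise. Choose $s_*\in F$. Impose the conditions
\[
f_1(s)=0\quad\text{for }s\in F\setminus\{s_*\},\qquad\langle f_1\rangle_\A=0.
\]
These are at most $k$ linear conditions on $R$. Under them, $f_1$ vanishes on $F$, so Lemmas \ref{lem:local} and \ref{lem:random} give
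\[
\sum_s|f_1(s)|\le2S^2/k.
\]
(If $F=\X$, the left side is zero.) The second equation in \eqref{eq:recursion} has the form required by Lemma \ref{lem:local}, with $\operatorname{diag}(f_1)R$ in place of $R$ and with $b=|f_1|$. Applying that lemma with the set $\{s_*\}$ yields
\[
|f_2|\le2\sum_s|f_1(s)|\le4S^2/k.
\]
Substitution in \eqref{eq:d2} proves (ii).
\end{proof}

\subsection{Lower bounds for testers}\label{sec:lower}

Changing the law of the samples is a linear perturbation of $P(p)-I$. Theorem \ref{thm:curv} therefore says that, at every positive law $p$, the function $\ln a$ cannot curve sharply downward in many directions at once. A maximum principle converts this into the existence of a distant law that the machine still accepts.

\begin{theorem}\label{thm:lower}
Let $n\ge2$ and $0<\eps\le1/8$. For any $S$-state machine on $[n]$, put $a^*=\sup\{a(p):\TV(p,u)\ge\eps\}$. Then:
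\begin{enumerate}
\item[(i)] $a^*\ge e^{-32S\eps}\,a(u)$;
\item[(ii)] $a^*\ge\exp(-34000\,S^2\eps^2/n)\,a(u)$, if $n\ge4$;
\item[(iii)] $a^*\ge a(u)$, if $S\le n/2$.
\end{enumerate}
\end{theorem}

The proof is in SI Section \ref{si:lower}. We have not tried to optimize the constants.

\subsection{Construction of testers}\label{sec:upper}

\subsubsection{Testers built from coins}

\begin{definition}
A \textbf{coin} is a map, possibly randomized, from one sample to $\{\text{heads},\text{tails},\text{blank}\}$. Let $h^+$ and $h^-$ be the probabilities of heads and tails under a given law. The coin is \textbf{live} if $h^++h^->0$, and its \textbf{bias} is then $\beta=|h^+-h^-|/(h^++h^-)$.
\end{definition}

To toss a coin, a machine stays in its current state until a sample gives a result other than blank.

\begin{theorem}\label{thm:upper}
Let $N\ge1$ coins and weights $w_1,\dots,w_N>0$ be given. Suppose that:
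\begin{enumerate}
\item[(a)] under every null law, all the coins are live and have bias zero;
\item[(b)] under every alternative, either some coin is not live or $\sum_iw_i\beta_i\ge\eps$.
\end{enumerate}
Then there is a tester with error $\delta$ and
\[
O\Big(N+L+\frac{\sqrt L\,\|w\|_{2/3}+L\,\|w\|_1}{\eps}\Big)
\]
states. It is deterministic if the coins are.
\end{theorem}

The proof is in SI Section \ref{si:upper}.

\subsubsection{Illustrative examples: identity and uniformity testing}

In identity testing, the null law is a given law $q$ on $[n]$, and the alternatives are the laws with $\TV(p,q)\ge\eps$.

\begin{corollary}\label{cor:identity}
For every $q$ on $[n]$ and $0<\eps\le1$, there is an identity tester with error $\delta$ and
\[
O\Big(n+\frac{\sqrt L\,\|q\|_{2/3}+L}{\eps}\Big)\le O\Big(n+\frac{\sqrt{nL}+L}{\eps}\Big)
\]
states.
\end{corollary}

\begin{proof}
Use one coin for each $x$ with $q_x>0$. It shows tails with probability $q_x/2$, whatever the sample. It shows heads with probability $1/2$ if the sample is $x$, and never otherwise. This coin is always live, and $\beta_x=|p_x-q_x|/(p_x+q_x)$. Hence
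\[
\TV(p,q)=\sum_x(q_x-p_x)^+\le\sum_{x:\,q_x>0}2q_x\beta_x.
\]
Apply Theorem \ref{thm:upper} with $w_x=2q_x$. H\"older's inequality gives $\|q\|_{2/3}\le\sqrt n$.
\end{proof}

Without randomization, we compare the two halves of each dyadic interval instead.

\begin{lemma}\label{lem:det}
For uniformity testing on $[n]$, $n\ge2$, there are fewer than $2n$ deterministic coins satisfying (a) and (b), with weights such that $\|w\|_{2/3}=O(\sqrt n)$ and $\|w\|_1=O(\ln n)$.
\end{lemma}

The proof is in SI Section \ref{si:det}.

\subsection{The memory complexity of uniformity testing}

\begin{theorem}\label{thm:main}
For $n\ge2$, $0<\eps\le1/8$ and $0<\delta\le1/3$,
\[
\Srand(n,\eps,\delta)=\Theta\Big(n+\frac{\sqrt{nL}+L}{\eps}\Big),
\qquad
\Sdet(n,\eps,\delta)=O\Big(n+\frac{\sqrt{nL}+L\ln n}{\eps}\Big).
\]
In particular, $\Sdet$ and $\Srand$ have the same order when $L\le n/\ln^2n$. For fixed $\delta$, both are $\Theta(n+\sqrt n/\eps)$.
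\end{theorem}

\begin{proof}
The upper bounds follow from Corollary \ref{cor:identity}, and from Theorem \ref{thm:upper} with Lemma \ref{lem:det}.

For the lower bound, a tester satisfies $a^*/a(u)\le\delta/(1-\delta)\le e^{-L/2}$. The three parts of Theorem \ref{thm:lower} then give
\[
S\ge\frac{L}{64\eps},\qquad S\ge\frac{\sqrt{nL}}{261\eps}\quad(n\ge4),\qquad S>\frac n2.
\]
For $n<4$ we have $\sqrt{nL}\le2L$, so the first inequality covers the missing case. The last two assertions follow from $\Srand\le\Sdet$ and $\ln n\le\sqrt n$.
\end{proof}

Together with Corollary \ref{cor:identity}, this shows that the uniform law is the hardest null law for identity testing, up to a constant factor.

\section{Further Examples}\label{sec:further}

\subsection{Closeness testing}

Here each sample is a pair with law $p\times q$, where both laws on $[n]$ are unknown. The null hypothesis is $p=q$, and the alternatives satisfy $\TV(p,q)\ge\eps$. In terms of samples, this problem is strictly harder than uniformity testing \cite{CDVV}. In terms of states it is not, unless $\delta$ is very small.

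\begin{theorem}\label{thm:close}
For $n\ge2$ and $0<\eps\le1/8$, the least number of states of a randomized closeness tester with error $\delta$ is at least $\Srand(n,\eps,\delta)$ and at most
\[
O\Big(n+\frac{\sqrt{nL}+Ln^{1/4}}{\eps}\Big).
\]
It therefore has the order \eqref{eq:answer} when $L\le\sqrt n$, and it is $\Theta(n+\sqrt n/\eps)$ for fixed $\delta$.
\end{theorem}

The lower bound holds because a randomized machine can generate the second sample from $u$ by itself. For the upper bound, comparing $p_x$ with $q_x$ for every $x$ detects a discrepancy that is spread over many symbols. A concentrated discrepancy survives a suitable compression of the alphabet, and we then repeat the argument. The details are in SI Section \ref{si:close}.

\subsection{Entropy estimation}

An \textbf{entropy estimator} is a machine whose states carry real labels. It has accuracy $\eps$ and error $\delta$ if, for every $p$, the long run frequency of states whose label differs from $H(p)=-\sum_xp_x\log_2p_x$ by more than $\eps$ is at most $\delta$. Frequencies are averaged as in the definition of $a(p)$.

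\begin{theorem}\label{thm:entropy}
For $n\ge2$ and $0<\eps\le1$, there is a deterministic entropy estimator with accuracy $\eps$, error $\delta$ and $O(nL^2\eps^{-8})$ states. For fixed $\eps\le1/50$ and fixed $\delta$, the least number of states is therefore $\Theta(n)$.
\end{theorem}

This removes the factor $\log^4n$ from the upper bound of \cite{BOSent} at fixed accuracy. The dependence on $\eps$ is worse than the $\eps^{-2}$ obtained there. The construction uses a dyadic tree, as in Lemma \ref{lem:det}, and is given in SI Section \ref{si:entropy}.

\section{Conclusion}\label{sec:conclusion}

We determined the memory complexity of uniformity testing up to a constant factor, and with it the worst case complexity of identity testing. For a fixed error probability we did the same for closeness testing and for entropy estimation at fixed accuracy. The main tool, Theorem \ref{thm:curv}, applies to every finite irreducible Markov chain whose rates depend linearly on parameters.

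Several questions remain. We do not know whether deterministic uniformity testers need the term $L\ln n/\eps$ when $L$ exceeds $n/\ln^2n$. The order for closeness testing with $L>\sqrt n$ is open, as is the dependence of entropy estimation on $\eps$. Finally, our testers may read a number of samples exponential in $n$ before they settle. The model permits this, but it would be interesting to know how many states are needed with polynomially many samples.

\appendix
\setcounter{section}{18}
\section{Supplementary Information (SI)}

\subsection{Proof of Lemma \ref{lem:local}}\label{si:local}

There is nothing to prove for $t\in F$, so fix $t\notin F$. Put $g(z)=G_F(z,t)/\pi_t$. Then $g\ge0$, $g$ vanishes on $F$, and
\[
(Qg)(s)=-\one_{\{s=t\}}/\pi_t\qquad\text{for }s\notin F.
\]
Since $f$ vanishes on $F$, we have $\sum_s\pi_sf(s)(Qg)(s)=-f(t)$. Multiplying $(\pi f)Q+\pi R=0$ by the column vector $g$ and using $R\one=0$ therefore gives
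\[
f(t)=\sum_s\pi_s\sum_{z\ne s}R_{sz}\big(g(z)-g(s)\big).
\]
Define
\[
V^\pm(s)=\pi_s\sum_{z\ne s}Q_{sz}\big(g(z)-g(s)\big)^\pm.
\]
Then $|f(t)|\le\sum_sb(s)\big(V^+(s)+V^-(s)\big)$, and it suffices to show that
\begin{equation}\label{eq:V}
V^+(s)+V^-(s)\le2\,\hat\PP_t[\tau_s\le\tau_F]\qquad\text{for every }s.
\end{equation}

First let $s=t$. By the strong Markov property, $g$ is largest at $t$. Hence $V^+(t)=0$ and $V^-(t)=-\pi_t(Qg)(t)=1$. The right side of \eqref{eq:V} equals $2$.

Now let $s\ne t$. If $s\in F$, then $g(s)=0$ and $V^-(s)=0$. If $s\notin F$, then $(Qg)(s)=0$ and $V^-(s)=V^+(s)$. In both cases it remains to bound $V^+(s)$. Put $E=F\cup\{s\}$. Splitting a path at time $\tau_E$ gives
\[
G_F(z,t)\le G_E(z,t)+G_F(s,t),
\]
so $(g(z)-g(s))^+\le G_E(z,t)/\pi_t$. By \eqref{eq:rev} and the second formula in \eqref{eq:elim}, applied to the reversed chain,
\[
V^+(s)\le\sum_{z\notin E}\frac{\pi_sQ_{sz}G_E(z,t)}{\pi_t}
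=\sum_{z\notin E}\hat G_E(t,z)\hat Q_{zs}
=\hat\PP_t[X(\tau_E)=s]
=\hat\PP_t[\tau_s\le\tau_F].
\]
This proves \eqref{eq:V}. \qed

\subsection{Proof of Theorem \ref{thm:lower}}\label{si:lower}

Let $K$ be the set of laws $p$ with $|np_x-1|\le4\eps$ for all $x$. Call a coordinate \emph{frozen} if equality holds there. Let $K^*$ be the set of laws in $K$ with at least $n/2$ frozen coordinates. Every $p\in K^*$ satisfies $\TV(p,u)\ge\eps$. The set $K^*$ is nonempty, since we may raise $\lfloor n/2\rfloor$ coordinates of $u$ by $4\eps/n$ and lower as many others. We prove the three inequalities with $\sup_{K^*}a$ in place of $a^*$.

We use one elementary fact about polytopes. Suppose a box meets an affine subspace of dimension $m$. Then every extreme point of the intersection has at least $m$ coordinates at an endpoint of their range. Otherwise some nonzero direction in the subspace would leave all such coordinates unchanged, and the point could be moved both ways.

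Delete the states that no word can reach from $s_0$. This does not change $a$ or increase $S$. We may assume that $\A$ is still nonempty.

\medskip\noindent\textbf{Irreducible machines.} Suppose first that $P(u)$ is irreducible. Then $P(p)$ is irreducible for every positive law $p$, and $a(p)>0$ is the stationary probability of $\A$.

Let $p\in K$, so that $p_x\ge1/(2n)$ for all $x$. For $d\in\mathbb R^n$ with $\sum_xd_x=0$, put $Q=P(p)-I$ and $R_d=\sum_xd_xP_x$. Then
\begin{equation}\label{eq:Rd}
R_d\in\mathcal R(Q),\qquad Q+\theta R_d=P(p+\theta d)-I,\qquad\|R_d\|_Q\le2n\|d\|_\infty.
\end{equation}

\emph{Part (i).} Integrating Theorem \ref{thm:curv}(i) along a segment of $K$ gives
\begin{equation}\label{eq:lip}
|\ln a(p)-\ln a(p')|\le8Sn\|p-p'\|_\infty\qquad\text{for }p,p'\in K.
\end{equation}
Take $p'=u$ and any $p\in K^*$.

\emph{Part (ii).} Put $k=\lfloor n/4\rfloor\ge n/8$ and $\Lambda=33S^2/k^2$. Let $p$ maximize
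\[
\Psi(p)=\ln a(p)+\Lambda\sum_x(np_x-1)^2
\]
over the compact set $K$. We claim that $p\in K^*$.

If not, more than $n/2$ coordinates of $p$ are not frozen, so there are at least $2k+1$ of them. Consider the vectors $d$ that are supported on these coordinates, have sum zero, and are such that $R_d$ lies in the subspace of Theorem \ref{thm:curv}(ii) for $Q=P(p)-I$. They form a linear space of dimension at least $k$. By the fact above, this space contains a vector $d$ with $\|d\|_\infty=1/n$ and with $|d_x|=1/n$ for at least $k$ values of $x$. Theorem \ref{thm:curv}(ii) and \eqref{eq:Rd} give
\[
\frac{\mathrm d^2}{\mathrm d\theta^2}\Psi(p+\theta d)\Big|_{\theta=0}\ge-\frac{64S^2}{k}+2\Lambda k>0.
\]
But $p+\theta d\in K$ for all small $\theta$ of either sign. This contradicts maximality and proves the claim.

Since $\Psi(p)\ge\Psi(u)=\ln a(u)$, we conclude that
\[
\ln a(p)\ge\ln a(u)-16\Lambda n\eps^2\ge\ln a(u)-34000\,S^2\eps^2/n.
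\]

\emph{Part (iii).} Let $\pi$ be stationary for $P(u)$. The $S$ linear equations $\sum_xp_x\,\pi P_x=\pi$ in $p\in\mathbb R^n$ are satisfied by $u$. Adding them gives $\sum_xp_x=1$. Their solutions form an affine space of dimension at least $n-S\ge n/2$. An extreme point $p$ of its intersection with the box $\{|np_x-1|\le4\eps\}$ therefore lies in $K^*$. The chain $P(p)$ has stationary distribution $\pi$, so $a(p)=a(u)$.

\medskip\noindent\textbf{General machines.} For $0<\eta<1$, modify the machine so that at each step it returns to $s_0$ with probability $\eta$ and otherwise follows $P_x$. The new machine has the same states and is irreducible. Its acceptance frequency is
\[
a^\eta(p)=\eta\sum_{j\ge0}(1-\eta)^j\,\PP[M_j\in\A],
\]
where $M_j$ is the original chain. Convergence of Ces\`aro means implies convergence of Abel means, so $a^\eta(p)\to a(p)$ as $\eta\to0$.

By \eqref{eq:lip} and $a^\eta\le1$, the functions $a^\eta$ are Lipschitz on $K$ with a constant independent of $\eta$. The convergence is therefore uniform on $K$. Apply the irreducible case to $a^\eta$ and let $\eta\to0$. \qed

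\subsection{Proof of Theorem \ref{thm:upper}}\label{si:upper}

Put $W=\sum_iw_i^{2/3}$, and define
\[
\lambda_i=\min\big\{1,\ (L/W)^{1/2}w_i^{1/3}\big\},\qquad
k_i=\Big\lceil\frac{7Lw_i}{\eps\lambda_i}\Big\rceil,\qquad
\ell=\lceil\log_2(1/\delta)\rceil.
\]
Then $\sum_i\lambda_i^2\le L$. Since $w_i/\lambda_i\le w_i+(W/L)^{1/2}w_i^{2/3}$, we also have
\begin{equation}\label{eq:ksum}
\sum_ik_i\le N+\frac{7\big(L\|w\|_1+\sqrt L\,\|w\|_{2/3}\big)}{\eps}.
\end{equation}

\medskip\noindent\textbf{The machine.} There are two absorbing states, accept and reject, and $\A=\{\text{accept}\}$. Thus $a(p)$ is the probability of ever reaching accept. The machine alternates between two phases, starting with the first.
\begin{enumerate}
\item For $i=1,\dots,N$ in turn, run two walks from $0$ to $\pm k_i$ using coin $i$. As soon as a pair of walks ends on the same side, go to phase 2. If all $N$ pairs end on opposite sides, move to accept.
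\item Toss coin $1$ twice, and repeat this up to $N+\ell$ times. As soon as the two tosses in a pair differ, go to phase 1. If all $N+\ell$ pairs agree, move to reject.
\end{enumerate}
This takes at most $6\sum_ik_i+3(N+\ell)+2$ states, which is within the stated bound by \eqref{eq:ksum}. The only randomness is that of the coins.

\medskip\noindent\textbf{The error.} If some coin is not live, phase 1 can never be completed and $a(p)=0$. Suppose that all coins are live. Let $\alpha$ be the probability that one pass through phase 1 ends in accept, and let $\rho$ be the probability that one pass through phase 2 ends in reject. By \eqref{eq:walk},
\[
\alpha\le2^{-N}\exp\Big(-2\sum_i\ln\cosh(k_i\beta_i)\Big),\qquad
\rho=\Big(\frac{1+\beta_1^2}{2}\Big)^{N+\ell},\qquad
a(p)=\frac{\alpha}{\alpha+(1-\alpha)\rho}.
\]
Under a null law, $\alpha=2^{-N}$ and $\rho=2^{-N-\ell}$. Hence $1-a(p)\le\rho/\alpha=2^{-\ell}\le\delta$.

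For the alternatives, note that for $y\ge0$ and $0<\lambda\le1$,
\[
\ln\cosh y\ge\tfrac13\min\{y,y^2\}\ge\tfrac13(\lambda y-\lambda^2).
\]
The first inequality follows from $\ln\cosh y\ge y^2/2-y^4/12$ when $y\le1$, and then from convexity when $y\ge1$. Assumption (b) now gives
\[
\sum_i\ln\cosh(k_i\beta_i)\ge\frac13\Big(\frac{7L}{\eps}\sum_iw_i\beta_i-L\Big)\ge2L.
\]
So $\alpha\le2^{-N}\delta^4$, while $\rho\ge2^{-N-\ell}$. Therefore
\[
a(p)\le2\alpha/\rho\le2^{\ell+1}\delta^4\le4\delta^3\le\delta. \qquad\qed
\]

\subsection{Proof of Lemma \ref{lem:det}}\label{si:det}

Identify the alphabet with the integers modulo $n$. Put $D=\lceil\log_2n\rceil$ and $m=2^D$, so that $n\le m<2n$. Let $\phi$ be reduction modulo $n$ on $\{0,\dots,m-1\}$.

For $0\le j<D$, there are $2^j$ dyadic intervals $v\subseteq\{0,\dots,m-1\}$ of length $2^{D-j}$. We say they have depth $j$. Let $v_0$ and $v_1$ be the halves of $v$. They have the same length, which is less than $n$. Hence $\phi$ is injective on each half, and $\phi(v_0)$ and $\phi(v_1)$ are distinct cyclic intervals of equal size.

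Coin $v$ shows heads on $\phi(v_0)\setminus\phi(v_1)$, tails on $\phi(v_1)\setminus\phi(v_0)$, and blank elsewhere. Under $u$ it is live and unbiased. Give it the weight $w_v=2^{1-j}$. There are $m-1$ coins, and
\[
\|w\|_1=2D,\qquad\|w\|_{2/3}=2\Big(\sum_{j<D}2^{j/3}\Big)^{3/2}\le16\sqrt m.
\]

To check (b), let $p$ be a law under which all coins are live. Put $Z=\sum_yp_{\phi(y)}\in[1,2]$ and $\tilde p_y=p_{\phi(y)}/Z$. Let $\tilde u$ be uniform on $\{0,\dots,m-1\}$. Since $|1-nZ/m|\le\sum_x|p_x-Z/m|$,
\begin{equation}\label{eq:lift}
\|p-u\|_1\le2\sum_x|p_x-Z/m|\le2Z\|\tilde p-\tilde u\|_1\le4\|\tilde p-\tilde u\|_1.
\end{equation}

For coin $v$, we have $h^+-h^-=Z(\tilde p(v_0)-\tilde p(v_1))$ and $0<h^++h^-\le Z\tilde p(v)$. Thus
\[
\Big|\frac{\tilde p(v_0)}{\tilde p(v)}-\frac12\Big|\le\frac{\beta_v}{2}.
\]
Generate points with laws $\tilde u$ and $\tilde p$ by descending the dyadic tree, coupling the two choices optimally while the paths agree. The uniform path visits an interval $v$ of depth $j$ with probability $2^{-j}$. The paths therefore first separate at $v$ with probability at most $2^{-j}\beta_v/2=w_v\beta_v/4$. Together with \eqref{eq:lift}, this gives
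\[
\TV(p,u)\le4\,\TV(\tilde p,\tilde u)\le\sum_vw_v\beta_v. \qquad\qed
\]

\subsection{Closeness testing: proof of the upper bound}\label{si:close}

The following lemma is a special case of the results of \cite{BGIKS}. We include its proof.

\begin{lemma}\label{lem:hash}
Let $n\ge n_*=2^{38}$, $m=\lfloor n/16\rfloor$ and $k=\lfloor n/n_*\rfloor$. There is an $n\times m$ stochastic matrix $B$ such that $\|zB\|_1\ge\frac34\|z\|_1$ for every row vector $z$ with at most $k$ nonzero entries.
\end{lemma}

\begin{proof}
Let each $x\in[n]$ make $16$ independent uniform choices in $[m]$. Let $B_{xy}$ be the fraction of these choices equal to $y$. List the choices made by a set of $s\le k$ symbols, and call a choice a \emph{repeat} if its value occurred earlier in the list. The number of repeats does not depend on the order of the list. The probability that it is at least $2s$ is at most $2^{16s}(16s/m)^{2s}$.

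There are at most $(en/s)^s$ sets of size $s$, and $m\ge n/32$. A union bound shows that the probability that some set has this many repeats is at most
\[
\sum_{s=1}^k(2^{36}s/n)^s\le\sum_{s\ge1}4^{-s}<1.
\]
Fix an outcome in which no set does.

Order the support of $z$ by decreasing $|z_x|$, and give each choice made by $x$ the mass $|z_x|/16$. For every $s$, the first $s$ symbols make at most $2s$ repeats. Summation by parts shows that the repeats have total mass at most $\|z\|_1/8$. For each $y$, the number $|(zB)_y|$ is at least the mass of the first choice of $y$ minus the mass of its repeats. Summing over $y$ gives $\|zB\|_1\ge(\frac78-\frac18)\|z\|_1$.
\end{proof}

For laws $p,q$ on $[n]$, put $d=p-q$ and
\[
\beta_x=\frac{|d_x|}{p_x+q_x+2/n}.
\]
The denominators sum to $4$. We claim that, for an absolute constant $C$,
\begin{equation}\label{eq:step}
\|d\|_1\le\frac Cn\sum_x\beta_x+2\|dB\|_1\quad\text{if }n\ge n_*,
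\qquad
\|d\|_1\le\frac Cn\sum_x\beta_x\quad\text{if }n<n_*.
\end{equation}
The second inequality follows from $|d_x|\le4\beta_x$.

For the first, consider $k$ coordinates on which $|d_x|$ is largest. If they carry at least $\frac78\|d\|_1$, Lemma \ref{lem:hash} gives
\[
\|dB\|_1\ge\big(\tfrac34\cdot\tfrac78-\tfrac18\big)\|d\|_1\ge\tfrac12\|d\|_1.
\]
Otherwise some other coordinate has $|d_x|\ge\|d\|_1/(8n)$, and so do all of these $k$. At least half of them have denominator at most $8/k$. Hence $\sum_x\beta_x\ge k^2\|d\|_1/(128n)$. Since $k\ge n/(2n_*)$, this proves \eqref{eq:step}.

Now apply the lemma repeatedly. This gives alphabets of sizes $n_0=n$ and $n_{j+1}=\lfloor n_j/16\rfloor$, ending at the first $J$ with $n_J<n_*$. Let $p^{(j)}$ and $q^{(j)}$ be the images of $p$ and $q$ on $[n_j]$.

For $0\le j\le J$ and $x\in[n_j]$, define coin $(j,x)$ as follows. Select one member of the sampled pair at random. With probability $1/2$, pass it through the first $j$ stochastic matrices, and otherwise replace it by a uniform element of $[n_j]$. If the result is $x$, show heads or tails according to which member was selected. Otherwise show blank. Then
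\[
h^+=\tfrac14\big(p^{(j)}_x+1/n_j\big),\qquad h^-=\tfrac14\big(q^{(j)}_x+1/n_j\big).
\]
All these coins are live, and they are unbiased when $p=q$. Their biases $\beta_{j,x}$ are the quantities in \eqref{eq:step} for $p^{(j)}$ and $q^{(j)}$. Iterating \eqref{eq:step} gives
\[
\|p-q\|_1\le\sum_{j,x}w_{j,x}\beta_{j,x},\qquad w_{j,x}=C2^j/n_j.
\]
Since $1\le n_j\le16^{-j}n$, there are at most $2n$ coins, and
\[
\sum_{j,x}w_{j,x}^{2/3}\le C^{2/3}n^{1/3}\sum_j2^{-2j/3}=O(n^{1/3}),
\qquad
\|w\|_1\le C2^{J+1}=O(n^{1/4}).
\]
Theorem \ref{thm:upper} completes the proof of Theorem \ref{thm:close}. \qed

\subsection{Entropy estimation: proof of Theorem \ref{thm:entropy}}\label{si:entropy}

Encode the symbols as distinct strings of $D=\lceil\log_2n\rceil$ bits. For $1\le r\le D$, let $H_r\in[0,1]$ be the conditional entropy of bit $D-r+1$ given the first $D-r$ bits. By the chain rule, $H(p)=\sum_rH_r$. The machine estimates $H_1,\dots,H_D$ in this order, so that it stores the longest prefixes while its counters are smallest. Put
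\[
\eps_r=\frac{\eps}{8r^2},\qquad T_r=\lceil2/\eps_r\rceil,\qquad K_r=\big\lceil\eps_r^{-2}\ln(4r^2/\delta)\big\rceil.
\]

\medskip\noindent\textbf{The machine.} Stage $r$ consists of $K_r$ trials. In a trial, the machine stores the first $D-r$ bits $v$ of a fresh sample. It waits for $T_r$ further samples that begin with $v$, and finds the fraction $\hat b$ of them whose next bit is $1$. The score of the trial is the binary entropy $h_2(\hat b)$, rounded down to a multiple of $\eps_r$. Each trial ends almost surely, because $v$ has positive probability.

At the end of the stage, the machine adds the average score to a running total and rounds the total down to a multiple of $\eps_r$. After stage $D$, it enters an absorbing state labelled by the total. The labels of the other states are irrelevant.

\medskip\noindent\textbf{The error.} Given $v$, let $b$ be the conditional probability that the next bit is $1$. Then $h_2(b)-\E h_2(\hat b)$ is the expected relative entropy of the Bernoulli law with mean $\hat b$ from that with mean $b$. Bounding relative entropy by the $\chi^2$ divergence shows that it lies between $0$ and $1/(T_r\ln2)\le\eps_r$.

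The scores in stage $r$ are thus independent, lie in $[0,1]$, and have mean within $2\eps_r$ of $H_r$. By Hoeffding's inequality, their average is within $3\eps_r$ of $H_r$, except with probability at most $2e^{-2K_r\eps_r^2}\le\delta/(2r^2)$. With probability at least $1-\delta$, the final error is therefore at most $4\sum_r\eps_r\le\eps$.

\medskip\noindent\textbf{The number of states.} During stage $r$, the machine holds:
\begin{itemize}
\item the prefix $v$, or a mark indicating that none is stored;
\item two counters bounded by $T_r$, and the index of the trial;
\item the sum of the scores, with at most $K_r/\eps_r+1$ values;
\item the running total, with at most $r/\eps_r+1$ values.
\end{itemize}
This takes $O(2^{D-r}rK_r^2\eps_r^{-4})=O(n\,2^{-r}r^{19}L^2\eps^{-8})$ states. The sum over $r$ is $O(nL^2\eps^{-8})$, and there are only $O(D^3/\eps)$ absorbing states.

\medskip\noindent\textbf{The lower bound.} We use the reduction from \cite{BOSent}. Let $\eps\le1/50$. If $\TV(p,u)\ge1/8$, Pinsker's inequality gives
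\[
H(p)\le\log_2n-\frac1{32\ln2}<\log_2n-2\eps.
\]
Declare a state accepting when its label is at least $\log_2n-\eps$. This turns any estimator into a uniformity tester for distance $1/8$ with error $\delta$. By Theorem \ref{thm:lower}(iii), it has more than $n/2$ states. \qed

\end{document}
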